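\documentclass[a4paper,11pt]{article}
\title{\bf On the existence and uniqueness of\\ generalized spherical twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\wW}{\mathcal{W}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\newcommand{\lr}{\longrightarrow}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\REnd}{\mathbf{R}End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\id}{id}

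\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
We determine which simple objects on a smooth projective variety of
dimension at least two admit a twist autoequivalence of non-zero degree.
They are the objects which are invariant under the canonical bundle and
whose derived deformation algebra has cohomology groups of bounded
dimension. The twists then form an infinite cyclic group, generated by
Toda's twist over a noncommutative dg base. New examples come from rigid
sheaves.
\end{abstract}

\section{Introduction}
This paper determines the exact range of Toda's construction~\cite{To} of
autoequivalences from infinitesimal families of objects. We let the base
of the family be noncommutative and differential graded, and show that the
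construction then accounts for all twists along a simple object. We also
give a numerical condition which is necessary and sufficient for a twist
to exist.

\vspace{3mm}

Throughout, $X$ is a smooth complex projective variety of dimension
$d\ge 2$. Let $\eE$ be a family of objects of $D(X)$ over a commutative
artinian local $\C$-algebra $R$, with closed fibre $E$. Extending the work
of Seidel and Thomas~\cite{ST}, Toda imposed the two conditions
\begin{itemize}
\item $\Hom^{\ast}_X(\eE,E)\cong\C\oplus\C[-d]$,
\item $E\otimes\omega_X\cong E$,
\end{itemize}
and obtained an autoequivalence $T_{\eE}$ with distinguished triangles
\begin{align}\label{tri}
\RHom_X(\eE,F)\otimes_R\eE\lr F\lr T_{\eE}(F).
\end{align}
Donovan and Wemyss~\cite{DW} introduced noncommutative bases in order to
treat arbitrary flopping curves, and Kawamata~\cite{Ka} extended this to
simple collections of sheaves. Segal~\cite{Se} observed that the
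$\PP$-twists of Huybrechts and Thomas~\cite{HT} have the same shape, over
the dual numbers with a generator of degree $-1$. Twists along objects with
a monogenic Ext algebra appear in~\cite{Add},~\cite{Kr}, and spherical
functors~\cite{AL} give a general framework. On the algebraic side,
Grant~\cite{Gr} constructed twists from periodic algebras. Booth~\cite{Bo}
and Zhang~\cite{Zh} used truncations of derived quotients as bases. In
particular, Zhang obtains spherical functors from a dg algebra equipped
with a normal periodicity element.

These results leave open which objects have a twist at all, and whether an
object can have twists of some other kind. We begin with the formula
(\ref{tri}) itself. Artinian dg algebras, which need not be commutative,
and families over them are defined in Section~\ref{sec:tw}.

\begin{thm}\label{A}
Let $\eE$ be a family over a local artinian dg algebra $R$, with fibre
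$E\neq 0$. Then $T_{\eE}$ is an autoequivalence if and only if
$$\dim\Hom^{\ast}_X(\eE,E)=2\quad\mbox{and}\quad E\otimes\omega_X\cong E.$$
In this case the two classes have degrees $0$ and $d-\inf R$, where
$\inf R$ is the lowest degree in $H^{\ast}(R)$.
\end{thm}

Next we start from $E$ alone. We call $E=E_1\oplus\cdots\oplus E_r\in D(X)$
a \emph{simple collection} if $\Hom^{<0}(E,E)=0$ and
$\dim\Hom(E_i,E_j)=\delta_{ij}$. When $r=1$ we call $E$ \emph{simple}.
A \emph{twist along $E$ of degree $p$} is an autoequivalence $\Phi$ such that
\begin{itemize}
\item the kernel of $\Phi$ is isomorphic to $\oO_{\Delta}$ in
$D(X\times X)/\gen{E^{\vee}\boxtimes E}$,
\item $\Phi(E)\cong E[-p]$.
\end{itemize}
For $r=1$, the first condition implies the second for some $p$
(Lemma~\ref{one}). Spherical twists, $\PP$-twists and Toda's twists are
examples. Put
$$A=\REnd_X(E),\qquad \Gamma=\REnd_A(\C^r),\qquad b_n=\dim H^{-n}(\Gamma).$$
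The Koszul dual $\Gamma$ is the derived noncommutative deformation algebra
of $E$, and $H^0(\Gamma)$ is the ordinary one (\textit{cf.}~\cite{ELO},
\cite{Bo}). The numbers $b_n$, $n\ge 0$, may be infinite. The main result
of the paper is as follows.

\begin{thm}\label{B}
Let $E$ be a simple collection with $E\otimes\omega_X\cong E$. The following
conditions are equivalent.
\begin{itemize}
\item[\rm(i)] There is a twist along $E$ other than the identity.
\item[\rm(ii)] There is an autoequivalence $\Phi$ such that
$\Phi(E)\cong E[-p]$ for some $p\neq 0$, and $\Phi(F)\cong F$ in
$D(X)/\gen{E}$ for each object $F$.
\item[\rm(iii)] $\sup_n b_n<\infty$.
\item[\rm(iv)] $b_0<\infty$, and $b_n+\cdots+b_{n+d-2}$ does not tend to
infinity with $n$.
\item[\rm(v)] $b_0<\infty$, and there is $p\ge d-1$ such that $b_n=0$ for
$p-d+2\le n<p$.
\end{itemize}
If they hold, the twists along $E$ form an infinite cyclic group. The
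positive degrees which occur are exactly the integers $p$ in {\rm(v)}. The
twist of such a degree $p$ is $T_{\eE}$, for a family $\eE$ over
$R\simeq\tau_{>-p}\Gamma$ with fibre $E$.
\end{thm}

For $r=1$, condition (ii) itself forces $E\otimes\omega_X\cong E$. If $E$ is
a sheaf, every $\Phi$ as in (ii) is a twist (Proposition~\ref{sheaf}); we do
not prove this last statement for complexes. Curves must be excluded from
Theorem~\ref{B}, since a point on a curve is spherical and has $b_0=\infty$.

The central implication is from (iv) to (i), where a bound on dimensions
has to produce a functor. We attach to $E$ a sequence of rigid objects, and
the bound forces two of them to be isomorphic. This use of open orbits
follows Dugas's argument~\cite{Du} for modules over self-injective algebras.

In Section~\ref{sec:ex} we decide which line bundles admit a twist. We also
construct new autoequivalences from rigid sheaves whose Ext algebra is not
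monogenic, and show that the Ext algebra does not determine whether a twist
exists. In Section~\ref{sec:P} we remove the comparison of moduli spaces
assumed in Toda's theorem on deformations of $\PP$-twists.

\subsection*{Notations and conventions}
\begin{itemize}
\item $D(X)\subset\Dqc(X)$ are the bounded coherent and the unbounded
quasi-coherent derived categories. Tensor products, duals $F^{\vee}$ and
pull-backs are derived. We put $\Hom^n(F,F')=\Hom(F,F'[n])$, and write
$\gen{F}$ for the thick subcategory generated by $F$.
\item $\Phi^{\pP}$ is the integral transform with kernel $\pP$. By Orlov's
theorem an autoequivalence of $D(X)$ has a unique kernel, so it extends to
$\Dqc(X)$.
\item $\inf$ and $\sup$ of a graded object are its extreme non-zero degrees.
For a complex they refer to its cohomology.
\end{itemize}

\section{Generalized spherical twists over dg algebras}\label{sec:tw}
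\subsection*{Simple collections}
Let $E$ be a simple collection. The category $\gen{E}$ has a bounded
t-structure whose heart $\aA$ has finite length, with simple objects
$E_1,\dots,E_r$ (see~\cite{AN},~\cite{KN}). We denote its cohomology
functors by $H^n_{\aA}$. We write $Y\sim Y'$ if $Y$ and $Y'$ are isomorphic
in $\Dqc(X)/\gen{E}$. The next lemma is a form of simple-minded
reduction~\cite{Jin}.

\begin{lem}\label{lift}
Let $Y,Y'\in\Dqc(X)$ satisfy $\Hom^{<s}(Y,E)=0$ and $\Hom^{<t}(E,Y')=0$.
Then the map
$$\Hom(Y,Y')\lr\Hom_{\Dqc(X)/\gen{E}}(Y,Y')$$
is injective if $s+t\ge 1$, and bijective if $s+t\ge 2$.
\end{lem}
\textit{Proof}.
For $S\in\gen{E}$, let $S'=\tau_{\le -s}S$ be its truncation with respect to
$\aA$. Every morphism $Y\to S$ factors through $S'$. If $s+t\ge 1$, then
$\Hom(S',Y')=0$. A morphism which vanishes in the quotient factors through
some $S$, so injectivity follows.

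A morphism in the quotient has the form $u^{-1}f$, where $f\colon Y\to Z$
and $Y'\stackrel{u}{\to}Z\to S$ is a triangle with $S\in\gen{E}$. If
$s+t\ge 2$, then $\Hom^1(S',Y')=0$, so $S'\to S$ lifts to $Z$. After
subtracting from $f$ a composition $Y\to S'\to Z$, we may assume that
$Y\to Z\to S$ is zero. Then $f$ factors through $u$. $\quad\square$

\begin{lem}\label{one}
Let $r=1$. Every simple object $S\in\gen{E}$ is a shift of $E$. If
$E\otimes\omega_X\in\gen{E}$, or if condition {\rm(ii)} of Theorem~\ref{B}
holds, then $E\otimes\omega_X\cong E$.
\end{lem}
\textit{Proof}.
Let $a\le b$ be the extreme degrees of $H^{\ast}_{\aA}(S)$. A quotient $E$
of $H^b_{\aA}(S)$ and a subobject $E$ of $H^a_{\aA}(S)$ give a non-zero
composition $S\to E[-b]\to S[a-b]$. Hence $a=b$, the composition is
invertible, and $S\cong E[-b]$. If $S=E\otimes\omega_X$, comparing
cohomology sheaves gives $b=0$.

Assume (ii) and put $Y=E\otimes\omega_X$. Since $\Phi$ commutes with the
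Serre functor, $Y\sim Y[-p]$. Thus $Y\sim Y[-n]$ for arbitrarily large $n$.
For large $n$, Lemma~\ref{lift} lifts this isomorphism to
$\Hom^{-n}(Y,Y)=0$. So $Y\in\gen{E}$. $\quad\square$

\vspace{3mm}

Suppose now that $E\otimes\omega_X\cong E$, so that $\omega_X$ permutes the
$E_i$. For $Y\in\Dqc(X)$ put
$$\alpha(Y)=\inf\Hom^{\ast}(E,Y),\qquad\beta(Y)=\sup\Hom^{\ast}(E,Y).$$
Serre duality gives $\Hom^n(Y,E)\cong\Hom^{d-n}(E,Y)^{\ast}$. Hence
Lemma~\ref{lift} applies with
\begin{align}\label{st}
s+t=d-\beta(Y)+\alpha(Y'),
\end{align}
and every non-zero $S\in\gen{E}$ satisfies
\begin{align}\label{amp}
\inf H^{\ast}_{\aA}(S)=\alpha(S),\qquad\sup H^{\ast}_{\aA}(S)=\beta(S)-d.
\end{align}
From (\ref{st}) we obtain the following.

\begin{cor}\label{uniq}
Assume $E\otimes\omega_X\cong E$. If $Y\sim Y'$ and
$\Hom^{\ast}(E,Y\oplus Y')$ is concentrated in $d-1$ consecutive degrees,
then $Y\cong Y'$.
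\end{cor}

Applied on $X\times X$, this gives both the invertibility and the
uniqueness of twists. We call a kernel \emph{admissible} if it is
isomorphic to $\oO_{\Delta}$ modulo $\gen{\EE}$, where
$\EE=E^{\vee}\boxtimes E$. Since $\Phi^{\EE}(Y)=\RHom(E,Y)\otimes E$, an
admissible kernel $\pP$ satisfies
\begin{align}\label{triv}
\Phi^{\pP}(Y)\sim Y\quad\mbox{whenever }\dim\Hom^{\ast}(E,Y)<\infty.
\end{align}
In particular $\Phi^{\pP}$ preserves $\gen{E}$.

\begin{prop}\label{ker}
Assume $E\otimes\omega_X\cong E$. If $\pP$ is admissible and
$\Phi^{\pP}(E)\in\aA[-p]$, then $\Phi^{\pP}$ is a twist of degree $p$. The
twists along $E$ form a group, on which the degree is an injective
homomorphism to $\mathbb{Z}$.
\end{prop}
\textit{Proof}.
By the K\"unneth formula, $\EE$ is a simple collection on $X\times X$. It is
invariant under $\omega_{X\times X}$, and
$$\Hom^{\ast}(\EE,\pP)\cong\Hom^{\ast}(E,\Phi^{\pP}(E)).$$
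If $p=0$, this space and $\Hom^{\ast}(\EE,\oO_{\Delta})$ lie in degrees
$[0,d]$. As $d+1\le 2d-1$, Corollary~\ref{uniq} gives
$\pP\cong\oO_{\Delta}$.

For general $p$, write $\Phi=\Phi^{\pP}$. Composition with $\Phi$ takes the
kernel $\EE$ to $E^{\vee}\boxtimes\Phi(E)\in\gen{\EE}$. Therefore admissible
kernels are closed under composition. Passing to the kernel of the right
adjoint is an exact contravariant operation. It fixes $\oO_{\Delta}$ and
takes $\EE$ to $E^{\vee}\boxtimes(E\otimes\omega_X)[d]\cong\EE[d]$. So the
right adjoint $\Psi$ of $\Phi$ has an admissible kernel, and
$\Psi(E)\in\gen{E}$. The space
$\Hom^{\ast}(E,\Psi(E))=\Hom^{\ast}(\Phi(E),E)$ lies in degrees $[-p,d-p]$,
so $\Psi(E)\in\aA[p]$ by (\ref{amp}). The case $p=0$ now shows that
$\Phi\Psi\cong\id\cong\Psi\Phi$. Finally, $\Phi[p]$ restricts to an
autoequivalence of $\aA$, so it permutes the $E_i$. $\quad\square$

\subsection*{$R$-spherical families}
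An \emph{artinian dg algebra} is a dg $\C$-algebra $R$ in degrees $\le 0$
such that $\dim H^{\ast}(R)<\infty$ and the quotient of $H^0(R)$ by its
radical is $\C^r$. It is \emph{local} if $r=1$. Let $k_1,\dots,k_r$ be its
simple modules. The dg modules with finite dimensional cohomology form the
category $D_{\mathrm{fd}}(R)$; they are the iterated extensions of shifts of
the $k_i$.

A \emph{family} over $R$ is a complex $\eE$ of quasi-coherent sheaves on $X$
with a left dg action of $R$, such that each $E_i=k_i\otimes_R\eE$ belongs
to $D(X)$. Its \emph{fibre} is $E=\bigoplus E_i$.

The bimodule $R$ is an iterated extension of shifts of the simple
bimodules. Hence $\eE=R\otimes_R\eE$, with its $R$-action, is an iterated
extension of shifts of the objects $k_j\otimes_{\C}E_i$. Dualizing this
filtration, we see that
$$\eE\in\gen{E},\qquad\eE^{\vee}\boxtimes_R\eE\in\gen{E^{\vee}\boxtimes E}.$$
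We define $T_{\eE}$ by the kernel
$\Cone(\eE^{\vee}\boxtimes_R\eE\to\oO_{\Delta})$, where the arrow is
evaluation. This kernel is admissible and gives the triangles (\ref{tri}).
For an ordinary commutative $R$ it is the kernel of~\cite{To}.

We use the adjoint functors $\sF=-\otimes_R\eE$ and $\sG=\RHom(\eE,-)$, and
the cone $\sC=-\otimes_R\Cone(R\to\REnd(\eE))$ of the unit. The counit
$\sF\sG\sF(M)\to\sF(M)$ is split by the unit, so
\begin{align}\label{TF}
T_{\eE}\sF(M)\cong\sF\sC(M)[1].
\end{align}

\begin{defi}
A family $\eE$ is $R$-spherical of degree $p>0$ if
$E\otimes\omega_X\cong E$ and
\begin{align}\label{sph}
\Hom^{\ast}(\eE,E_i)\cong\C\oplus\C[-p-1]\quad\mbox{for all }i.
\end{align}
\end{defi}

\begin{thm}\label{equ}
Let $\eE$ be $R$-spherical of degree $p$. Then $E$ is a simple collection,
$T_{\eE}$ is a twist along $E$ of degree $p$, and
$R\simeq\tau_{\le 0}\REnd(\eE)$.
\end{thm}
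\textit{Proof}.
The unit $k_i\to\sG(E_i)$ is adjoint to the identity of $E_i$, so it is
non-zero. By (\ref{sph}) it identifies $k_i$ with $\tau_{\le 0}\sG(E_i)$.
Hence $\Hom^n(E_j,E_i)\cong\Hom^n_R(k_j,k_i)$ for $n\le 0$, and $E$ is a
simple collection. Moreover $\sC(k_i)\cong k_j[-p-1]$ for some $j$. By
(\ref{TF}) we get $T_{\eE}(E_i)\cong E_j[-p]$, and Proposition~\ref{ker}
applies.

The functor $\sF\colon D_{\mathrm{fd}}(R)\to\gen{E}$ takes simple modules to
simple objects of $\aA$, so it is t-exact and preserves lengths. Serre
duality gives $\alpha(\eE)=d-p-1$, hence $\inf R=d-p-1$ by (\ref{amp}). It
follows that $\inf\sC(R)\ge d$, which proves the last claim. $\quad\square$

\vspace{3mm}

Conversely, the action of $R$ can be recovered from the underlying object.

\begin{prop}\label{fam}
Let $E$ be a simple collection with $E\otimes\omega_X\cong E$, and let
$\eE\in\gen{E}$ satisfy {\rm(\ref{sph})} with $p>0$. Then
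$R=\tau_{\le 0}\REnd(\eE)$ is artinian, and $\eE$ is an $R$-spherical family
with fibre $E$.
\end{prop}
\textit{Proof}.
We represent $\eE$ by an injective resolution, on which $R$ acts. Let $\wW$
be the class of $S\in\gen{E}$ with $H^{\ast}_{\aA}(S)$ in degrees
$[d-p-1,0]$. By (\ref{amp}), $\eE\in\wW$. By (\ref{sph}), the functor
$\Hom(\eE,-)$ is exact and faithful on $\aA$. Since $d\ge 2$, (\ref{sph})
also gives
$$\Hom(\eE,S)\cong\Hom(\eE,H^0_{\aA}(S))\qquad(S\in\wW).$$
Thus $H^0_{\aA}(\eE)$ is a projective cover of $E$ in $\aA$, with
endomorphism algebra $H^0(R)$. So $R$ is artinian, with simple modules
$k_i=\tau_{\le 0}\sG(E_i)$.

It remains to show $\sF(k_i)\cong E_i$. We prove that the counit
$$\epsilon_S\colon\sF(\tau_{\le 0}\sG(S))\lr S$$
is invertible for all $S\in\wW$. This is clear for $S=\eE$. In general,
form the triangle
$$S'\lr\Hom(\eE,S)\otimes_{\C}\eE\lr S.$$
The second arrow is surjective on $\Hom(\eE,-)$, hence on $H^0_{\aA}$. So
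$S'\in\wW$, and $\tau_{\le 0}\sG$ takes this triangle to a triangle.
Therefore $\Cone(\epsilon_S)\cong\Cone(\epsilon_{S'})[1]$. For every
$S\in\wW$, the cohomology sheaves of $\Cone(\epsilon_S)$ lie in degrees
$\le\sup E$. Iterating, they lie in degrees $\le\sup E-n$ for all $n$, so
they vanish. $\quad\square$

\subsection*{Proof of Theorem~\ref{A}}
Let $R$ be local, and let $H^{\ast}$ be a cohomological functor on
$D_{\mathrm{fd}}(R)$ such that $H^{\ast}(\C)$ is non-zero and bounded. For
$M\neq 0$, the extreme degrees of $H^{\ast}(M)$ are
\begin{align}\label{ext}
\begin{array}{lll}
\inf H^{\ast}(\C)+\inf M,&\sup H^{\ast}(\C)+\sup M&(\mbox{covariant case}),\\
\inf H^{\ast}(\C)-\sup M,&\sup H^{\ast}(\C)-\inf M&(\mbox{contravariant case}).
\end{array}
\end{align}
Indeed, these are bounds by d\'evissage. To see that they are attained, take
morphisms $\C[-\inf M]\to M$ and $M\to\C^{g}[-\sup M]$ which are respectively
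injective and surjective on cohomology. Here $g$ is the minimal number of
generators of the top cohomology of $M$. Then apply the bounds to the cone
of the first morphism and the fibre of the second. For
$H^{\ast}=\Hom^{\ast}(\sF(-),Y)$, this also shows that the lowest term of
$H^{\ast}(M)$ has dimension at least $g$.

Assume the two conditions of the theorem. The natural morphism $\eE\to E$ is
surjective on the top cohomology sheaf, so $\Hom(\eE,E)\neq 0$. By
(\ref{ext}) and Serre duality,
$$\sup\Hom^{\ast}(\eE,E)=\sup\Hom^{\ast}(E,E)-\inf R\ge d.$$
Hence $\eE$ is $R$-spherical, and Theorem~\ref{equ} applies. In particular
$E$ is simple, so the displayed number is $d-\inf R$.

Conversely, assume that $T=T_{\eE}$ is an equivalence. (A related abstract
statement for conservative functors is~\cite[Corollary 3.3]{Zh}; we argue
directly.) Put $M_n=\sC^n(\C)\in D_{\mathrm{fd}}(R)$. By (\ref{TF}),
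\begin{align}\label{same}
\Hom^{\ast}(\sF M_n,\sF M_n)\cong\Hom^{\ast}(E,E).
\end{align}
By (\ref{ext}), the lowest degree on the left is
$\inf\Hom^{\ast}(E,E)+\inf M_n-\sup M_n$. So $M_1$ is concentrated in one
degree $q$. Let $\nu$ be its dimension. Then $M_n$ is a shifted module of
dimension $\nu^n$, and needs at least $\nu^n/\dim H^0(R)$ generators. These
numbers are bounded by (\ref{same}), so $\nu=1$. We obtain
$T(E)\cong E[1-q]$ and a triangle
\begin{align}\label{GE}
\C\lr\sG(E)\lr\C[-q].
\end{align}

Put $Y=E\otimes\omega_X$, and let $\eta\colon\id\to T$ be the natural
transformation in (\ref{tri}). It vanishes on the image of $\sF$, in
particular on $T(E)$. So every $f\colon T(E)\to Y[d]$ satisfies
$$\eta_{Y[d]}\circ f=T(f)\circ\eta_{T(E)}=0.$$
Since $T(Y[d])\cong T(E)\otimes\omega_X[d]$, Serre duality gives $\eta_Y=0$.
Therefore
$$\sF\sG(Y)\cong Y\oplus Y[-q],$$
and $Y\in\gen{E}$. Applying (\ref{ext}) first to the cohomology sheaves of
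$\sF(-)$ and then to $\Hom^{\ast}(\sF(-),Y)$, we find
$$\max(0,q)=\sup\sG(Y)=\sup\Hom^{\ast}(E,Y)-\inf R\ge d.$$
So $q\ge d$. Now (\ref{GE}) shows that $\dim\Hom^{\ast}(\eE,E)=2$ and, by
adjunction, that $E$ is simple. Lemma~\ref{one} gives $Y\cong E$.
$\quad\square$

\section{Existence of twists}\label{sec:exist}
In this section $E$ is a simple collection with $E\otimes\omega_X\cong E$.

\subsection*{The derived deformation algebra}
Let $\lL\subset\Dqc(X)$ be the localizing subcategory generated by $E$. The
functor $\RHom(E,-)$ identifies $\lL$ with the derived category of
$A$~\cite{Ke}. The inclusion of $\lL$ has a right adjoint $\gamma$, which
preserves direct sums. We call $Y\in\lL$ \emph{finite} if
$\dim\Hom^{\ast}(E,Y)<\infty$. The following facts are due to Keller and
Nicol\'as~\cite{KN}.

\begin{lem}\label{wt}
\begin{itemize}
\item[\rm(a)] There are $I_i\in\lL$ such that $\Hom^{\ast}(E_j,I_i)$ is
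concentrated in degree $0$ and has dimension $\delta_{ij}$.
\item[\rm(b)] If $Y,Y'\in\lL$ and $\alpha(Y)>\beta(Y')$, then $\Hom(Y,Y')=0$.
\item[\rm(c)] A finite object $Y$ has a finite filtration by triangles
$Y^{\ge n+1}\to Y^{\ge n}\to W_n$, where
$W_n=\bigoplus_i\Hom^n(E_i,Y)\otimes I_i[-n]$.
\end{itemize}
\end{lem}
\textit{Proof}.
Use minimal, strictly unital $A_{\infty}$-models over $\C^r$ for
$A=\C^r\oplus A^{>0}$ and for its modules. With arguments in $A^{>0}$, the
structure maps of a module strictly raise the degree, and the components of
a morphism do not lower it. The second observation gives (b). The first
shows that the elements of degree $\ge n$ form a submodule, and that a
module concentrated in one degree is a sum of shifted summands of
$A/A^{>0}$. These summands are the $I_i$. $\quad\square$

\vspace{3mm}

Put $I=\bigoplus I_i$. This is the module $\C^r$ of the introduction, so
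$\Gamma=\REnd(I)$. By (b), $H^{>0}(\Gamma)=0$. Put
$h^n(Y)=\dim\Hom^{-n}(Y,I)$. Then $h^n(I)=b_n$, while for $S\in\gen{E}$ the
number $h^n(S)$ is the length of $H^n_{\aA}(S)$. By (c),
\begin{align}\label{h0}
h^0(Y)\le b_0\dim\Hom(E,Y)\quad\mbox{for finite }Y\mbox{ with }\alpha(Y)\ge 0.
\end{align}
An endomorphism of $I_i$ is invertible if and only if it is non-zero on
$\Hom(E_i,I_i)$. So the $I_i$ are pairwise non-isomorphic objects with local
endomorphism rings. By Lemma~\ref{lift} this remains true modulo $\gen{E}$,
and the Krull--Schmidt theorem applies to sums of their shifts in the
quotient.

\begin{prop}\label{per}
For $p>0$, the following conditions are equivalent.
\begin{itemize}
\item[\rm(a)] There is a twist along $E$ of degree $p$.
\item[\rm(b)] $I\sim I[-p]$.
\item[\rm(c)] Some $\eE\in\gen{E}$ satisfies {\rm(\ref{sph})}.
\item[\rm(d)] $E$ is the fibre of an $R$-spherical family of degree $p$.
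\end{itemize}
They imply $p\ge d-1$, $b_{n+p}=b_n<\infty$ for $n\ge 0$, and $b_n=0$ for
$p-d+2\le n<p$. In {\rm(d)} we have $R\simeq\tau_{>-p}\Gamma$.
\end{prop}
\textit{Proof}.
An autoequivalence $\Phi$ with $\Phi(E)\cong E[-p]$ preserves $\lL$, and
$\Phi(I)\cong I[-p]$ by Lemma~\ref{wt}(c). Thus (a) implies (b) by
(\ref{triv}). Given (b), Lemma~\ref{lift} lifts the isomorphism to a
morphism in $\Dqc(X)$, so there is a triangle
\begin{align}\label{U}
U\lr I\lr I[-p],\qquad U\in\gen{E}.
\end{align}
Then $\Hom^{\ast}(E_i,U)\cong\C\oplus\C[-p-1]$, and $\eE=U[p+1-d]$ satisfies
(\ref{sph}) by Serre duality. Proposition~\ref{fam} shows that (c) implies
(d), and Theorem~\ref{equ} that (d) implies (a).

Let $\eE$ be any family as in (d). By Lemma~\ref{wt}(c), $U=\eE[d-p-1]$ fits
into a triangle (\ref{U}). By (\ref{amp}), the extreme degrees of
$H^{\ast}_{\aA}(U)$ are $0$ and $p+1-d$. So $p\ge d-1$, and in the triangle
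$$\Gamma[p]\lr\Gamma\lr\RHom(U,I)$$
the last term has finite dimensional cohomology in degrees
$[d-p-1,0]\subset(-p,0]$. This is therefore the truncation triangle of
$\Gamma$, which proves the claims about $b_n$.

Since $\RHom(U,I[-p])$ lies in positive degrees, the map
$R\simeq\tau_{\le 0}\REnd(U)\to\RHom(U,I)$ is a quasi-isomorphism of right
$R$-modules. The left action of $\Gamma$ on $\RHom(U,I)$ thus defines, up to
quasi-isomorphism, a morphism of dg algebras $\Gamma\to R$. By the triangle
above it identifies $R$ with $\tau_{>-p}\Gamma$. $\quad\square$

\subsection*{From boundedness to periodicity}
We move the shifts of $I$ into a fixed range of degrees. This is the
fundamental domain construction of Amiot~\cite{Am} and Guo~\cite{Guo} for
cluster categories, together with an estimate of size.

\begin{lem}\label{Yn}
Assume $b_0<\infty$. Then all $b_n$ are finite. There are finite objects
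$Y_n\sim I[n]$, $n\ge 0$, with $Y_0=I$ and the following properties.
\begin{itemize}
\item[\rm(a)] $\Hom^{\ast}(E,Y_n)$ lies in degrees $[0,d-2]$.
\item[\rm(b)] There is a triangle $S_n\to Y_n\to Y_{n+1}[-1]$ with
$S_n\in\aA$ of length $b_n=h^0(Y_n)$.
\item[\rm(c)]
$\dim\Hom^{\ast}(E,Y_n)\le(b_n+\cdots+b_{n+d-2})\dim\Hom^{\ast}(E,E)$.
\item[\rm(d)] $\Hom^1(Y_n,Y_n)=0$.
\end{itemize}
\end{lem}
\textit{Proof}.
Let $Y$ be finite, with $\Hom^{\ast}(E,Y)$ in degrees $[0,d-1]$. The cone
$Y'$ of a non-zero morphism $E_i\to Y$ has the same properties, because
$\Hom(E,E_i)\to\Hom(E,Y)$ is injective. By Lemma~\ref{wt}(b) we have
$\Hom^1(Y',I)=0$. Hence $h^0(Y')=h^0(Y)-1$, and $h^m(Y')=h^m(Y)$ for $m>0$.
The number $h^0(Y)$ is finite by (\ref{h0}). So after exactly $h^0(Y)$ such
steps we reach an object with $\alpha\ge 1$. Starting from $Y_n$, we call
this object $Y_{n+1}[-1]$. By induction $h^m(Y_n)=b_{m+n}$ for $m\ge 0$,
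which proves (a), (b) and the finiteness of $b_n$.

The fibre $S$ of $Y_n\to Y_{n+d-1}[1-d]$ is an iterated extension of
$b_n+\cdots+b_{n+d-2}$ shifts of the $E_i$. By (a), the map
$\Hom^{\ast}(E,S)\to\Hom^{\ast}(E,Y_n)$ is surjective. This gives (c).

If $d=2$, then $Y_n$ is a sum of copies of the $I_i$, and (d) is clear. Let
$d\ge 3$. By Lemma~\ref{lift} and (\ref{st}), $\Hom(Y_n,Y_n[1])$ injects
into the corresponding space in the quotient. That space is isomorphic to
the space of morphisms $I\to I[1]$ in the quotient, which by the same lemma
is $\Hom(I,I[1])=0$. $\quad\square$

\vspace{3mm}

The next lemma is the usual finiteness of rigid objects of bounded size
(\textit{cf.}~\cite{HS} for complexes over algebras).

\begin{lem}\label{rigid}
Assume $b_0<\infty$. Up to isomorphism, there are only finitely many finite
objects $Y$ with $\Hom^1(Y,Y)=0$ and prescribed dimensions
$\dim\Hom^n(E_i,Y)$.
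\end{lem}
\textit{Proof}.
The dimensions determine $W=\bigoplus W_n$ in Lemma~\ref{wt}(c). Take a
minimal $A_{\infty}$-model of the dg category with objects $I_1,\dots,I_r$.
Its morphism spaces are finite dimensional in each degree by
Lemma~\ref{Yn}. Every $Y$ in question is a twisted complex
$Y_{\delta}=(W,\delta)$, where $\delta$ lies in the reduced affine algebraic
set
$$Z\subset\bigoplus_{n<n'}\Hom^1(W_n,W_{n'})$$
defined by the Maurer--Cartan equation.

Suppose $\Hom^1(Y_{\delta_0},Y_{\delta_0})=0$. The spaces
$\Hom^{\ast}(Y_{\delta_0},Y_{\delta})$ are computed by a differential
$\partial_{\delta}$ on $K^{\ast}=\Hom^{\ast}(W,W)$, which is polynomial in
$\delta$. The ranks of $\partial^0_{\delta}$ and $\partial^1_{\delta}$ are
lower semicontinuous. Their sum is at most $\dim K^1$, with equality at
$\delta_0$. So both are constant near $\delta_0$, and the kernels of
$\partial^0_{\delta}$ form a vector bundle there. Hence the identity of
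$Y_{\delta_0}$ extends to a regular family of morphisms
$f_{\delta}\colon Y_{\delta_0}\to Y_{\delta}$ near $\delta_0$. The function
$\dim\End(\Cone f_{\delta})$ is upper semicontinuous and vanishes at
$\delta_0$, so $f_{\delta}$ is invertible near $\delta_0$.

Thus the isomorphism classes in question are disjoint non-empty Zariski open
subsets of $Z$. Their number is at most the number of irreducible components
of $Z$. $\quad\square$

\subsection*{Autoequivalences which fix the objects of the quotient}
\begin{prop}\label{weak}
Condition {\rm(ii)} of Theorem~\ref{B} implies $\sup_nb_n<\infty$.
\end{prop}
\textit{Proof}.
Replacing $\Phi$ by its inverse if necessary, we assume $p>0$. For
$F\in D(X)$ put $v_n(F)=\dim\Hom^n(I,F)=\dim\Hom^n(I,\gamma F)$. This
vanishes for $n>\beta(F)$ by Lemma~\ref{wt}(b). Since $\Phi(I)\cong I[-p]$,
we have $v_n(\Phi F)=v_{n-p}(F)$. On the other hand $\Phi F\sim F$, and
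$\Hom^{\ast}(I,S)$ is finite dimensional for $S\in\gen{E}$ by Serre duality.
So $v_n(F)$ is finite if and only if $v_{n-p}(F)$ is, and the two are equal
for all but finitely many $n$. It follows that $\sup_nv_n(F)<\infty$.

Let $G$ be an object with $\gen{G}=D(X)$. It now suffices to prove
$I\in\gen{\gamma G}$. By~\cite{BV} we have
$\oO_{\Delta}\in\gen{G^{\vee}\boxtimes G}$. Applying
$\pP\mapsto\gamma\Phi^{\pP}(I)$, we get
$$I\in\gen{V\otimes_{\C}\gamma G},\qquad V=\Hom^{\ast}(G,I).$$
By Serre duality $\dim V^n=v_{d-n}(G\otimes\omega_X)$, which is finite for
all $n$ and zero for $n\ll 0$.

Say that $Y\in\lL$ is approximable if for every $N$ there is a triangle
$Y'\to Y\to Y''$ with $\alpha(Y')\ge N$ and $Y''\in\gen{\gamma G}$.
Truncating $V$ shows that $V\otimes\gamma G$ is approximable. This property
is preserved by shifts. It is also preserved by cones. Indeed, given
$Y_1\to Y_2$, first approximate $Y_2$, and then approximate $Y_1$ with
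$\alpha(Y_1')>\max(N,\beta(Y_2''))$. By Lemma~\ref{wt}(b) the morphism
descends to $Y_1''\to Y_2''$, and the $3\times 3$ lemma approximates the
cone. Thus $I$ is a retract of an approximable object $Y$. For $N=1$, the
retraction $Y\to I$ vanishes on $Y'$, so $I$ is a retract of $Y''$.
$\quad\square$

\vspace{3mm}

\noindent\textit{Proof of Theorem~\ref{B}}.
By Proposition~\ref{ker} and (\ref{triv}), (i) implies (ii). By
Proposition~\ref{weak}, (ii) implies (iii), which clearly implies (iv).

Assume (iv). By Lemma~\ref{Yn}(a) and (c), infinitely many $Y_n$ have the
same dimensions $\dim\Hom^m(E_i,Y_n)$. By Lemma~\ref{Yn}(d) and
Lemma~\ref{rigid}, $Y_n\cong Y_{n+p}$ for some $n$ and $p>0$. Hence
$I\sim I[-p]$, and Proposition~\ref{per} gives (i).

By Proposition~\ref{per}, every positive degree of a twist satisfies (v).
Conversely, let $p$ be as in (v). Lemma~\ref{Yn}(b) gives
$Y_{p-d+2}\cong Y_p[2-d]$. So $\Hom^{\ast}(E,Y_p)$ lies in degree $0$, and
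$Y_p$ is a sum of copies of the $I_i$. Since $Y_p\sim I[p]$, the
Krull--Schmidt theorem shows that there are $r$ summands and that they are
distinct. Thus $Y_p\cong I$, and there is a twist of degree $p$. The
remaining statements follow from Proposition~\ref{ker}, Theorem~\ref{equ}
and Proposition~\ref{per}. $\quad\square$

\begin{prop}\label{sheaf}
Suppose that $E$ is a sheaf. Let $\Phi$ be an autoequivalence with
$\Phi(E)\cong E[-p]$ for some $p\in\mathbb{Z}$, and $\Phi(F)\sim F$ for all
$F\in D(X)$. Then $\Phi$ is a twist along $E$.
\end{prop}
\textit{Proof}.
Let $F=\oO_X(-n)$, where $\oO_X(1)$ is ample and $n\gg 0$. Each
$\Hom^{\ast}(E_i,F)$ is non-zero and lies in degree $d$. So $\gamma F$ is a
sum of copies of the $I_i[-d]$, and $\gamma\Phi F$ is a sum of copies of the
$I_i[-d-p]$, with every $i$ occurring in both. From
$\gamma F\sim\gamma\Phi F$ we get $I\sim I[-p]$. By Proposition~\ref{per} we
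may compose $\Phi$ with a twist and assume $p=0$.

Corollary~\ref{uniq} now gives $\Phi(F)\cong F$ whenever $\Hom^{\ast}(E,F)$
lies in one degree. This applies to $\oO_X(-n)$ for $n\gg 0$, and to $\oO_x$
for general $x\in X$. For any $x$, it follows that
$H^{\ast}(X,\Phi(\oO_x)(n))=\C$ for $n\gg 0$, so $\Phi(\oO_x)$ is the
structure sheaf of a point. An autoequivalence with this property is an
automorphism of $X$ followed by tensoring with a line
bundle~\cite[Corollary 5.23]{Hu}. The automorphism fixes general points, and
$\Phi$ fixes $\oO_X(-n)$. Hence $\Phi\cong\id$. $\quad\square$

\section{Examples}\label{sec:ex}
\subsection*{Threefolds and line bundles}
On threefolds, the noncommutative twists of~\cite{DW},~\cite{Ka} and their
powers turn out to be the only twists along a simple object.

\begin{cor}
Let $d=3$, and let $E$ be simple with $E\otimes\omega_X\cong E$. There is a
non-trivial twist along $E$ if and only if $\dim H^0(\Gamma)<\infty$. The
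group of twists is then generated by $T_{\eE}$ for a family over
$H^0(\Gamma)$.
\end{cor}
\textit{Proof}.
By Theorem~\ref{B}(v), it suffices to show that $b_0<\infty$ implies
$b_1=0$. Lemma~\ref{wt}(c) gives a triangle
$I^{\oplus a}[-1]\to Y_1\to I^{\oplus c}$. By Lemma~\ref{Yn}(b),
$a=\dim\Hom^3(E,S_0)>0$. If $c>0$, some composition
$Y_1\to I^{\oplus c}\to I^{\oplus a}\to Y_1[1]$ is non-zero on $\Hom(E,-)$,
contrary to Lemma~\ref{Yn}(d). So $c=0$, and $b_1=0$ by (\ref{h0}).
$\quad\square$

\vspace{3mm}

The next statement is an analogue of the Bott--Samelson theorem on
manifolds with periodic geodesic flow. The varieties which occur are those
studied by Krug~\cite{Kr}, and the new part is the necessity.

\begin{cor}
A line bundle on $X$ admits a twist of non-zero degree if and only if
$\omega_X\cong\oO_X$ and the algebra $H=H^{\ast}(X,\oO_X)$ is generated by
one element.
\end{cor}
\textit{Proof}.
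By Lemma~\ref{one} we may assume $\omega_X\cong\oO_X$. The conjugates of
holomorphic forms make up a subalgebra of the Dolbeault algebra, so
$A\simeq H$. If $H^1\neq 0$, then $H$ is not monogenic, as $H^d\neq 0$. It
also has the exterior algebra on a class of degree one as a retract, so
$b_0=\infty$.

If $H^1=0$, let $\Lambda V$ be the minimal Sullivan model of $H$. Then
$\C\otimes_H\C$ has the same graded dimension as the free graded commutative
algebra on $V[1]$ (see~\cite{FHT}). With $v$ running over a basis of $V$,
$$\sum_nb_ns^n=\prod_{|v|\ \mathrm{even}}(1+s^{|v|-1})
\prod_{|v|\ \mathrm{odd}}(1-s^{|v|-1})^{-1}.$$
There is an odd generator, since $1<\dim H<\infty$. So the $b_n$ are bounded
if and only if $\dim V^{\mathrm{odd}}=1$ and $\dim V<\infty$. When $V$ and
$H$ are finite dimensional, Halperin's inequality
$\dim V^{\mathrm{even}}\le\dim V^{\mathrm{odd}}$ holds~\cite[\S 32]{FHT}.
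The models which remain are $\Lambda(y)$, and $\Lambda(x,y)$ with
$dy=x^{n+1}$. These are exactly the models of monogenic algebras.
$\quad\square$

\subsection*{Rigid sheaves obtained from $(0,-2)$-curves}
We now change the grading of Toda's example~\cite[Section 3]{To} by a
geometric construction. The device resembles the use of Enriques varieties
in~\cite{Kr}.

\begin{thm}\label{new}
For every $m\ge 3$ there are smooth projective varieties $X_0$, $X_1$ of
dimension $2m+5$, both containing $Z=\PP^{m+1}\times\PP^1$, such that
$E=\oO_Z$ has the following properties.
\begin{itemize}
\item On both varieties $E\otimes\omega\cong E$, and
$\Ext^{\ast}(E,E)\cong H^{\ast}(S^3\times S^{2m+2},\C)$ as graded algebras.
\item On $X_0$, the only twist along $E$ is the identity.
\item On $X_1$, the twists along $E$ are generated by one of degree $4m+2$.
Its base has cohomology
$H^{\ast}(R)\cong\C\oplus\C[2]\oplus\cdots\oplus\C[2m-2]$.
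\end{itemize}
\end{thm}
\textit{Proof}.
For $\lambda\in\{0,1\}$, let $V_{\lambda}$ be the threefold obtained by
gluing two copies of $\mathbb{A}^3$ by
$$(z',u',t')=(z^{-1},\ z^2u+\lambda zt^m,\ t).$$
Let $s\in\mathbb{G}_m$ act by $(z,u,t)\mapsto(z,s^mu,st)$. The curve
$C=\{u=t=0\}$ has normal bundle $N=\oO\oplus\oO(-2)$, with summands of
weights $1$ and $m$. So $A'=\REnd(\oO_C)$ has a weight grading
$A'=\bigoplus_wA'_w$. Its cohomology $H^{\ast}(C,\Lambda^{\ast}N)$ is one
dimensional in degrees $0,1,2,3$, with weights $0,1,m,m+1$.

Put $P=\PP^{m+1}$. Let $B$ be the total space of $\Omega_P(1)$, with zero
section $P$, and let $L$ be the pull-back of $\oO_P(-1)$ to $B$. The $i$-th
local Ext sheaf from $\oO_P$ to $\oO_P\otimes L^w$ is $\Omega^i_P(i-w)$. For
$0\le w\le m+1$, Bott's formula shows that it is acyclic unless $i=w$. The
local-to-global spectral sequence is multiplicative, so
\begin{align}\label{bott}
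\Ext^{\ast}_B(\oO_P,\oO_P\otimes L^w)=\C\cdot h^w\qquad(0\le w\le m+1),
\end{align}
where $h$ has degree $2$ and corresponds to a generator of
$H^1(P,\Omega_P)$.

Let $X_{\lambda}^{\circ}\to B$ be the bundle with fibre $V_{\lambda}$
associated to $L$, so that weight $w$ corresponds to $L^w$. It is affine
over $B\times\PP^1$, hence quasi-projective. Let $X_{\lambda}$ be a smooth
projective compactification. The normal bundle of
$Z=P\times C\subset X_{\lambda}^{\circ}$ has determinant
$\oO(-1-1-m,-2)=\omega_Z$. Hence $E\otimes\omega\cong E$. Taking invariants
in the K\"unneth formula on $(L\setminus 0)\times V_{\lambda}$, we get
quasi-isomorphisms of dg algebras
$$A\simeq\bigoplus_wA'_w\otimes\RHom_B(\oO_P,\oO_P\otimes L^w)
\simeq\bigoplus_{w\ge 0}A'_w\otimes h^w\simeq\bigoplus_wA'_w[-2w].$$
For the second one, map the free algebra $\C[h]$ to
$\bigoplus_w\RHom_B(\oO_P,\oO_P\otimes L^w)$ by choosing a cocycle for $h$,
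and use (\ref{bott}). Thus $H^{\ast}(A)$ has a basis in degrees
$0,3,2m+2,2m+5$. The two middle classes commute and multiply to the top
class, as they do in $H^{\ast}(C,\Lambda^{\ast}N)$. Their squares vanish for
degree reasons. This proves the first claim.

For $\lambda=0$ we have $V_0=\mathbb{A}^1\times T^{\ast}\PP^1$. So $A$ is a
tensor product of two dg algebras with the cohomology of $S^3$ and
$S^{2m+2}$, and both are formal for degree reasons. Therefore
$$\sum_nb_ns^n=(1-s^2)^{-1}(1-s^{2m+1})^{-1}.$$
The $b_n$ are unbounded, and Theorem~\ref{B} gives the second claim.

For $\lambda=1$, consider the local complete intersection
$C_m=\{u=t^m=0\}$. Its normal bundle, restricted to $C$, has transition
matrix $\left(\begin{smallmatrix}z^2&z\\0&1\end{smallmatrix}\right)$, so it
is $\oO(-1)^{\oplus 2}$. Hence $\Hom^{\ast}(\oO_{C_m},\oO_C)$ is two
dimensional. By Serre duality, so is the cohomology of the weight graded
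$A'$-module $M=\RHom(\oO_C,\oO_{C_m})$. The $t$-adic filtration makes $M$ an
iterated extension of free modules generated in weights $0,-1,\dots,1-m$.
So the $A$-module $\bigoplus_wM_w[-2w]$ corresponds to an iterated extension
$\eE$ of $E,E[2],\dots,E[2m-2]$, with $\dim\Hom^{\ast}(E,\eE)=2$. These
shifts are all even, so they are the $\aA$-cohomology of $\eE$. By
(\ref{amp}), $\alpha(\eE)=2-2m$ and $\beta(\eE)=d=2m+5$. Thus (\ref{sph})
holds with $p=4m+2$, and Proposition~\ref{fam} applies. The dimension of
$H^n(R)$ is the length of $H^n_{\aA}(\eE)$. Finally $p<2(d-1)$, so
$T_{\eE}$ generates the group of twists by Proposition~\ref{per}.
$\quad\square$

\begin{rmk}
The sheaf $E$ on $X_1$ has no first order deformations, and its Ext algebra
is not monogenic. Since the degree of a twist determines its base, no twist
along $E$ comes from a family over an ordinary algebra with fibre $E$.
\end{rmk}

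\section{Deformations of $\PP$-twists}\label{sec:P}
Let $\dim X=2n+1$, and let $j\colon X'\hookrightarrow X$ be a smooth
connected divisor with trivial normal bundle, for example a fibre of a
morphism to a curve. Let $P\in D(X')$ be a $\PP^n$-object. This means that
$P\otimes\omega_{X'}\cong P$ and $\Ext^{\ast}(P,P)\cong\C[h]/(h^{n+1})$ with
$h$ of degree $2$. The $\PP$-twist $\mathsf{P}$ of~\cite{HT} is a twist along
$P$ of degree $2n$. Put $E=j_{\ast}P$. Then $E\otimes\omega_X\cong E$, and the
standard triangle
\begin{align}\label{div}
P[1]\lr j^{\ast}E\lr P
\end{align}
shows that $E$ is simple with $\dim\Ext^1(E,E)\le 1$.

Toda~\cite[Section 4]{To} lifted $\mathsf{P}$ to the total space of a family
under a hypothesis $(\star)$. It requires the relative moduli space of $P$ to
be zero dimensional and to agree with the moduli space of $E$. The following
statement needs no such comparison, and its hypothesis is necessary for a
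twist to exist.

\begin{thm}
There is a non-trivial twist along $E=j_{\ast}P$ if and only if
$b_0<\infty$. In this case the group of twists is generated by $T_{\eE}$ for
a family $\eE$ over some $\C[t]/(t^{m+1})$, and
$T_{\eE}\circ j_{\ast}\cong j_{\ast}\circ\mathsf{P}$.
\end{thm}
\textit{Proof}.
The condition is necessary by Theorem~\ref{B}. Assume $b_0<\infty$. Starting
from $F_0=E$, we construct objects $F_m\in\aA$ of length $m+1$ with triangles
$$P[1]\lr j^{\ast}F_m\lr P\stackrel{\theta_m}{\lr}P[2].$$
If $\theta_m=0$, choose a retraction $j^{\ast}F_m\to P[1]$, and let $F_{m+1}$
be the fibre of the adjoint morphism $F_m\to E[1]$. The retraction factors as
$j^{\ast}F_m\to j^{\ast}E[1]\to P[1]$. The octahedral axiom and (\ref{div})
then give the triangle for $F_{m+1}$.

We have $\Hom(E,F_m)\cong\Hom(P,j^{\ast}F_m[-1])\cong\C$, so $m+1\le b_0$ by
(\ref{h0}). Hence some $\theta_m$ is a non-zero multiple of $h$. For
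$\eE=F_m$ we get
$$\Hom^{\ast}(\eE,E)\cong\Hom^{\ast}(j^{\ast}F_m,P)\cong\C\oplus\C[-2n-1].$$
So $\eE$ is $R$-spherical of the least possible degree $2n=d-1$. The base
$R=\End(\eE)$ is an ordinary local algebra of dimension $m+1$ with module
category $\aA$. It has one generator because $\dim\Ext^1(E,E)\le 1$.

Since $j^{\ast}E\in\gen{P}$, the kernels of $T_{\eE}\circ j_{\ast}$ and
$j_{\ast}\circ\mathsf{P}$ are both isomorphic to the kernel of $j_{\ast}$
modulo $\gen{P^{\vee}\boxtimes E}$. Both functors take $P$ to $E[-2n]$. So
the morphisms from $P^{\vee}\boxtimes E$ to either kernel lie in the $2n+2$
degrees from $2n$ to $4n+1$. The object $P^{\vee}\boxtimes E$ is simple and
invariant under the canonical bundle of $X'\times X$, which has dimension
$4n+1$. As $2n+2\le 4n$, Corollary~\ref{uniq} shows that the kernels are
isomorphic. $\quad\square$

\end{document}
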